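\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\US{{\mathrm S^{d-1}}}
\def\scrA{{\mathcal A}}
\def\scrG{{\mathcal G}}
\def\scrP{{\mathcal P}}
\def\scrQ{{\mathcal Q}}
\def\scrR{{\mathcal R}}
\def\scrS{{\mathcal S}}
\def\scrT{{\mathcal T}}
\def\eps{\varepsilon}
\def\sigmabar{\overline\sigma}
\def\Prob{\mathbf P}
\def\Exp{\mathbf E}
\def\mm{\mathbf m}
\def\QQ{\mathbf Q}
\def\one{\mathbf 1}

\title[The Lorentz gas in a general random medium]{The linear Boltzmann equation for the Lorentz gas in a general random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Boltzmann-Grad limit of the Lorentz gas whose scatterers are placed at the points of an arbitrary stationary ergodic point process of finite intensity. We prove that the limit is described by the linear Boltzmann equation, for almost every configuration, unless the exact position of some scatterer can be predicted with positive probability from the configuration at infinity. No rate of mixing and no regularity of the correlation measures is needed. The result holds in any dimension and covers all tail trivial processes and all ergodic Gibbs states. We also show that the mean-square displacement grows at most linearly as soon as a positive fraction of the scatterers is unpredictable. This excludes the superdiffusion found in the periodic Lorentz gas.
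\end{abstract}

\maketitle

\section{Introduction}

The Lorentz gas follows a single test particle through a fixed, infinite array of spherical scatterers. Lorentz argued in 1905 that the particle density satisfies the linear Boltzmann equation when the scatterers are small and far apart (the Boltzmann-Grad limit). Whether he was right depends on the array. For a Poisson process of scatterers the equation was derived by Gallavotti \cite{Ga}, and Spohn \cite{Sp} treated processes whose correlation functions are suitably bounded and factorize in the limit. Boldrighini, Bunimovich and Sinai \cite{BBS} proved convergence for almost every Poisson configuration. For a lattice the equation is false \cite{Go}. The correct limit, identified by Marklof and Str\"ombergsson \cite{MS11} (see also Caglioti and Golse \cite{CG}), is a flight process with memory and with a power law for the free path length. Marklof and T\'oth \cite{MT} proved that this process is superdiffusive, with displacement of order $\sqrt{t\log t}$. Power laws persist for quasicrystals \cite{MS14} and for lattices with random vacancies \cite{MV}, while the Boltzmann equation is recovered in certain lattice models with independent randomness tuned to the scatterer radius \cite{CPR,RW}. The general theory of \cite{MS24} yields a kinetic limit for any configuration that satisfies a uniform spherical equidistribution hypothesis. That hypothesis is verified there for periodic sets, cut-and-project sets and typical Poisson configurations. We refer to \cite{Ma} for a survey.

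These results leave open which feature of a medium is responsible for the failure of Lorentz's equation. Slow decay of correlations, singular correlations and a periodic density profile are natural suspects. We show here that none of them is enough. The equation holds for every stationary ergodic medium, except possibly when the remote part of the medium singles out exact locations for the scatterers. Superdiffusion requires, moreover, that \emph{all} scatterers sit at such locations.

Let $d\geq 2$. A \emph{medium} is a random locally finite set $\scrP\subset\RR^d$ whose distribution is invariant and ergodic under translations, and which has on average one point per unit volume. We use the scaling of \cite{MT}: put
\begin{equation}
\eps:=r^{(d-1)/d},
\end{equation}
and center a scatterer of radius $r$ at each point of $\eps\scrP$. The particle moves with unit speed between collisions. A collision with impact parameter $b$ changes its velocity $v$ to $v_+(v,b)$, by specular reflection or by one of the more general rules of Section \ref{sec:scat}. We write $x(t)$, $v(t)$ for position and velocity at time $t$, $\tau_n$ for the time of the $n$th collision and $v_n$ for the velocity after it. The displacement is $X(t):=\int_0^t v(s)\,ds$. The initial data $(x_0,v_0)$ are distributed according to a probability measure $\Lambda$ on $\RR^d\times\US$.

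Let $\sigmabar$ be the volume of the unit ball in $\RR^{d-1}$. In the \emph{Boltzmann flight process}, collisions occur at the times of a Poisson process of rate $\sigmabar$, and each impact parameter is chosen uniformly in the unit ball of $v^\perp$. Its density solves the linear Boltzmann equation
\begin{equation}\label{LB}
(\partial_t+v\cdot\nabla_x)f(t,x,v)=\int_{|b|<1}\big[f(t,x,v_+(v,b))-f(t,x,v)\big]\,db .
\end{equation}

Denote by $B_L(x)$ the open ball of radius $L$ about $x$, and put $B_L=B_L(0)$. The tail $\sigma$-field of the medium and the conditional intensity at infinity are
\begin{equation}
\scrT:=\bigcap_{L>0}\sigma(\scrP\setminus B_L),\qquad
\lambda(A):=\Exp\big(\#(\scrP\cap A)\bigm|\scrT\big).
\end{equation}
We regard $\lambda$ as a random measure, defined through a regular conditional distribution, and let $\scrA$ be the set of its atoms. A point of $\scrP$ is \emph{pinned} if it belongs to $\scrA$, and \emph{free} otherwise. Let $\kappa\in[0,1]$ be the mean number of free points per unit volume. Thus $\kappa=1$ if and only if $\lambda$ has no atoms almost surely. Our main result is the following.

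\begin{thm}\label{thm:main1}
Let $\scrP$ be a medium with $\kappa=1$. Then almost every realization of $\scrP$ has the following property. For every absolutely continuous $\Lambda$ and every $n\in\NN$, the vector
\begin{equation}
(x_0,v_0,\tau_1,v_1,\ldots,\tau_n,v_n)
\end{equation}
converges in distribution, as $r\to0$, to the corresponding vector of the Boltzmann flight process. In particular, the distribution of $(x(t),v(t))$ converges weakly to the solution of \eqref{LB} with initial datum $\Lambda$.
\end{thm}

The hypothesis holds for every medium with trivial tail, however slowly it mixes. It also holds for every ergodic Gibbs state, at any density and any positive temperature, whether or not it has crystalline order. These and other examples are discussed in Section \ref{sec:pinned}.

For such media the long-time behaviour is diffusive. Let $\theta(|b|)$ be the scattering angle, and set
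\begin{equation}\label{gamma}
\gamma:=\int_{|b|<1}\big(1-\cos\theta(|b|)\big)\,db .
\end{equation}
For hard spheres $\gamma=4\sigmabar/(d+1)$.

\begin{thm}\label{thm:main2}
Under the assumptions of Theorem \ref{thm:main1}, taking first $r\to0$ and then $T\to\infty$, the curves $t\mapsto X(tT)/\sqrt{T}$, $t\in[0,1]$, converge weakly in the uniform topology to Brownian motion with covariance matrix $\frac{2}{d\gamma}I_d$.
\end{thm}

The next theorem requires only that \emph{some} scatterers are free. Nothing is assumed about the others, not even the existence of a Boltzmann-Grad limit.

\begin{thm}\label{thm:main3}
Let $\scrP$ be a medium with $\kappa>0$.

(i) For almost every realization and every absolutely continuous $\Lambda$, the times of collisions with free scatterers converge in distribution, as $r\to0$, to a Poisson process of rate $\kappa\sigmabar$.

(ii) Let $x_0=0$ and let $v_0$ be uniformly distributed. Then, with $\Exp$ the average over $v_0$ and $\scrP$, we have for all $t>0$
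\begin{equation}\label{msd}
\limsup_{r\to0}\Exp\,|X(t)|^2\leq\frac{2t}{\kappa\gamma}.
\end{equation}
\end{thm}

For $\kappa=1$ the bound \eqref{msd} is asymptotically sharp as $t\to\infty$. It shows that superdiffusion as in \cite{MT} can occur only when $\kappa=0$, and that any positive density of free scatterers destroys it.

Two limitations should be stated. We prove no converse to Theorem \ref{thm:main1}: a medium with pinned points may still obey \eqref{LB}, and we do not know whether weak mixing is sufficient. Also, we always take $r\to0$ before $t\to\infty$. For joint limits in Poisson and periodic media see \cite{LT} and \cite{BBT}.

The proof combines a martingale estimate with a second moment bound. We replace the medium by its conditional intensity given a half-space that lies a large but fixed distance behind the particle, and show that the particle does not notice the replacement. The integral of this conditional intensity over a long thin tube has a variance which, averaged over all tubes, is controlled by its atoms alone. Each ingredient has a history. Compensators were used to prove Poisson convergence by Brown \cite{Br}. The variance bound is related to Rogers' mean value formula \cite{Ro} and to the free path estimates of Bourgain, Golse and Wennberg \cite{BGW}. The passage from one collision to the next by means of wave fronts follows \cite{MS11}, and \eqref{msd} rests on the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}.

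\section{The scattering map}\label{sec:scat}

Let $\scrS:=\{(v,b)\in\US\times\RR^d: b\cdot v=0\}$. We write $dv$ for the uniform probability measure on $\US$, $db$ for Lebesgue measure on $v^\perp$, and $d\mm=dx\,dv$. The position of a point $q$ relative to the ray $(x,v)$ is described by
\begin{equation}
u(x,v,q):=(q-x)\cdot v,\qquad b(x,v,q):=r^{-1}\big(x+u(x,v,q)\,v-q\big).
\end{equation}
A ray starting outside the scatterer at $q$ hits it when $u>0$ and $w:=|b|<1$. With $\hat b:=b/w$, the outgoing velocity and the exit parameter are then
\begin{equation}
v_+=v\cos\theta(w)+\hat b\sin\theta(w),\qquad s=w\big(-v\sin\theta(w)+\hat b\cos\theta(w)\big),
\end{equation}
and the particle leaves instantly from the point $q+r(s+\sqrt{1-w^2}\,v_+)$. We assume
\begin{itemize}
\item[(S)] {\em $\theta\in C^1((0,1))$, and $\theta'(w)\neq0$ for almost every $w$.}
\end{itemize}
Hard spheres correspond to $\theta(w)=\pi-2\arcsin w$, in which case $X(t)=x(t)-x_0$. In general the two differ by at most $2r$ per collision. If the particle starts inside a scatterer, reaches a scatterer that overlaps another, or its motion is otherwise undefined, we stop it. We will see that the probability of this, in bounded time, tends to zero.

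We will use three elementary facts. First, the scattering map rotates the frame $(v,\hat b)$ by the angle $\theta(w)$, so it preserves $dv\,db$. Among disjoint scatterers the flow therefore preserves $\mm$, and it is reversible.

Second, for fixed $v$ the Jacobian of $b\mapsto v_+$ is proportional to $|\theta'(w)|\,|w^{-1}\sin\theta(w)|^{d-2}$. Hence this map is a local diffeomorphism when $w$ lies in
\begin{equation}
\scrR:=\{w\in(0,1):\theta'(w)\sin\theta(w)\neq0\}.
\end{equation}
By (S) the open set $\scrR$ has full measure in $(0,1)$, since the zeros of $\sin\theta$ at which $\theta'\neq 0$ are isolated. We denote by $\scrR_\alpha$ the compact set of points at distance at least $\alpha$ from $\RR\setminus\scrR$.

Third, the symmetry $b\mapsto-b$ gives
\begin{equation}\label{moments}
\int_{|b|<1}(v_+-v)\,db=-\gamma v,\qquad \int_{|b|<1}|v_+-v|^2\,db=2\gamma .
\end{equation}

\section{Pinned and free scatterers}\label{sec:pinned}

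The $\sigma$-field $\scrT$ is translation invariant. Thus, for each fixed $z$, translating $\scrP$ by $z$ translates $\scrA$ by $z$ almost surely. The free points therefore form a stationary process, and $\kappa$ is well defined. It is rarely necessary to compute $\lambda$.

\begin{lem}\label{lem:free}
Let $\scrG\supset\scrT$ be a $\sigma$-field, possibly on an enlarged probability space, and let $\scrP'$ be a random subset of $\scrP$. If the conditional intensity of $\scrP'$ given $\scrG$ has no atoms, then all points of $\scrP'$ are almost surely free.
\end{lem}

\begin{proof}
The set $\scrA$ is countable and $\scrG$-measurable, so $\Exp(\#(\scrP'\cap\scrA)\mid\scrG)=0$.
\end{proof}

\emph{Trivial tail.} If $\scrT$ is trivial, then $\lambda$ is Lebesgue measure and $\kappa=1$. This includes all stationary determinantal processes with Hermitian kernel, such as the Ginibre process, whose tails are trivial by \cite{Ly,OO}.

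\emph{Gibbs states.} Suppose that the distribution of $\scrP\cap B_L$, given $\scrP\setminus B_L$, is absolutely continuous with respect to a Poisson process, for every $L$. Lemma \ref{lem:free} with $\scrP'=\scrP\cap B_L$ gives $\kappa=1$. By the Dobrushin-Lanford-Ruelle equations, this applies to every Gibbs state of a continuous particle system.

\emph{Displacements.} Take any medium $\scrP_0$, select each of its points independently with probability $p$, and move the selected points by independent, identically distributed, bounded vectors whose law has no atoms. Then $\kappa\geq p$. To see this, let $\scrP'$ consist of the displaced points originating in $B_L$, and let $\scrG$ be generated by everything except their displacements.

\emph{Subsets of a lattice.} Suppose $\scrP$ is contained in a randomly translated lattice. The remote part of $\scrP$ determines the translation, so $\kappa=0$. Free paths are at least as long as in the full lattice, where they have a power-law tail in the limit \cite{BGW,MS11}. The conclusion of Theorem \ref{thm:main1} therefore fails, no matter how random the set of occupied sites is.

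\section{Outline of the proof}\label{sec:outline}

In this section we state the central estimate, Proposition \ref{prop:key}, and reduce it to three lemmas.

Fix a rational $\delta\in(0,1)$. Let $\scrQ$ be the set of points of $\scrP$ that have no other point of $\scrP$ within distance $\delta$. Put $\scrQ^\circ:=\scrQ\setminus\scrA$, and let $\kappa_\delta$ be its intensity. \emph{Until Section \ref{sec:general} the particle moves among the scatterers $\eps\scrQ$}, and $r$ is so small that $\delta\eps>100r$.

We consider trajectories that start in a fixed ball $B$ and run for a bounded time. Since flights between scatterers are longer than $\delta\eps/2$, such trajectories stay in a larger ball $B'$, which does not depend on $r$ or $\delta$. Constants implied by $\ll$ and $O(\cdot)$ may depend on $d$, $\delta$, $\theta$, $B$, the time horizon and the test functions. The symbol $o(1)$ refers to $r\to0$.

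The \emph{record} of a trajectory up to time $t$ consists of $(x_0,v_0)$ and the triples $(\tau_j,v_j,\iota_j)$ with $\tau_j\leq t$. Here $\iota_j=1$ if the $j$th scatterer is free, and $\iota_j=0$ if not. The record is a point of
\begin{equation}
\Omega_t:=\bigsqcup_{n\geq0}\RR^d\times\US\times\big([0,t]\times\US\times\{0,1\}\big)^n .
\end{equation}
A function on $\Omega_t$ will be viewed as a function of the initial data.

We identify point sets with their counting measures. For a signed measure $\mu$ on $\RR^d$, let $\mu_r$ be its image under $x\mapsto\eps x$. Given $\eta\in(0,1)$ and a bounded function $\varphi$ on $\scrS$ that vanishes for $|b|\geq1$, set
\begin{equation}\label{Ndef}
N[\mu](x,v):=\int\one_{(0,\eta]}\big(u(x,v,q)\big)\,\varphi\big(v,b(x,v,q)\big)\,\mu_r(dq).
\end{equation}
This is a weighted count of the scatterers in the straight tube of length $\eta$ ahead of the particle. Since $\eps^d=r^{d-1}$, Lebesgue measure gives $N[dx](x,v)=\eta\int\varphi(v,b)\,db$.

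The following proposition says that, given the past, the expected number of free scatterers in this tube is proportional to its volume.

\begin{prop}\label{prop:key}
Almost surely, for all $t\geq0$, all rational $\eta\in(0,1)$, all $\varphi$ as above and all $\Psi\in C_c(\Omega_t)$,
\begin{equation}\label{eq:key}
\lim_{r\to0}\int\Psi\cdot N[\scrQ^\circ-\kappa_\delta\,dx]\big(x(t),v(t)\big)\,d\mm(x_0,v_0)=0 .
\end{equation}
\end{prop}

To prove it we insert an intermediate measure between $\scrQ^\circ$ and $\kappa_\delta\,dx$. Let $e$ be one of the $2d$ signed coordinate vectors and let $R\in\NN$. For $j\in\ZZ$ put
\begin{equation}
S_j:=\{x: j\leq x\cdot e<j+1\},\qquad \scrG_j:=\scrT\vee\sigma\big(\scrP\cap\{x\cdot e<j\}\big).
\end{equation}
The \emph{predicted medium} is the random measure $\mu^{e,R}$ whose restriction to each slab $S_j$ is the conditional intensity of $\scrQ^\circ\cap S_j$ given $\scrG_{j-R}$.

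Call a positive measure $\mu$ \emph{tame} if $\sup_x\mu(B_1(x))<\infty$. Both $\scrQ$ and $\mu^{e,R}$ are tame, with a bound depending only on $d$ and $\delta$. We say that $\mu$ has \emph{density} $c$ if $r^{d-1}\mu_r\to c\,dx$ vaguely. We measure the size of its atoms by
\begin{equation}
a(\mu):=\inf_{\rho>0}\;\limsup_{L\to\infty}\;L^{-d}\int_{B_L}\mu\big(B_\rho(x)\big)\,\mu(dx).
\end{equation}

\begin{lem}\label{mainlem1}
Almost surely every $\mu^{e,R}$ has density $\kappa_\delta$, and $\inf_R a(\mu^{e,R})=0$ for each $e$.
\end{lem}

The second lemma is deterministic. It shows that a measure with small atoms is nearly uniform along most tubes.

\begin{lem}\label{mainlem2}
Let $\mu$ be tame with density $c$, and let $\varphi$ be continuous. Then
\begin{equation}
\limsup_{r\to0}\int_{B'\times\US}\big|N[\mu-c\,dx]\big|^2\,d\mm\leq C\,a(\mu),
\end{equation}
where $C$ does not depend on $\mu$.
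\end{lem}

The third lemma shows that the particle cannot distinguish the medium from its prediction.

\begin{lem}\label{mainlem3}
Fix $e$, $R$, $\eta$ and a Lipschitz function $\varphi$ supported in $\{v\cdot e\geq 1/(2\sqrt d)\}$. Almost surely, for all $t\geq0$ and $\Psi\in C_c(\Omega_t)$,
\begin{equation}
\lim_{r\to0}\int\Psi\cdot N[\scrQ^\circ-\mu^{e,R}]\big(x(t),v(t)\big)\,d\mm(x_0,v_0)=0 .
\end{equation}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By the invariance of $\mm$ and Fubini's theorem, the integral in \eqref{eq:key} is $O(\|\varphi\|_{L^1(dv\,db)})$, uniformly in $r$. It is therefore enough to treat a countable family of Lipschitz functions whose span is dense in $L^1(\{|b|<1\})$. By a partition of unity we may assume that each of them satisfies the support condition of Lemma \ref{mainlem3} for some $e$. Write
\begin{equation}
\scrQ^\circ-\kappa_\delta\,dx=(\scrQ^\circ-\mu^{e,R})+(\mu^{e,R}-\kappa_\delta\,dx).
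\end{equation}
The contribution of the first term tends to zero by Lemma \ref{mainlem3}. By the Cauchy-Schwarz inequality, the invariance of $\mm$ and Lemma \ref{mainlem2}, the second contributes $O(a(\mu^{e,R})^{1/2})+o(1)$. Lemma \ref{mainlem1} makes this arbitrarily small.
\end{proof}

The rest of the paper is organized as follows. Section \ref{sec:flux} collects elementary bounds that hold for any separated configuration. Lemma \ref{mainlem2} is proved in Section \ref{sec:lines} and Lemma \ref{mainlem1} in Section \ref{sec:mart}, which also establishes a version of Lemma \ref{mainlem3} for rays issuing from a point. Section \ref{sec:fronts} decomposes the trajectories into families that resemble such point sources, and Section \ref{sec:proof} completes the proof of Lemma \ref{mainlem3}. In Section \ref{sec:limit} we describe all limit points of the dynamics. Section \ref{sec:general} removes the truncation and proves the theorems.

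\section{Flux estimates}\label{sec:flux}

If $\mu$ is tame, then $\mu_r$ gives mass $O((\rho/\eps)^d)$ to any ball of radius $\rho\geq\eps$. In particular $\mu_r(B')\ll r^{1-d}$. Summing over dyadic shells, and using $(r/\eps)^{d-1}=\eps$, we obtain for $\rho_0,\rho>0$
\begin{equation}\label{shell}
\sup_x\int_{\rho_0\eps\leq|q-x|\leq\rho}\Big(\frac{r}{|q-x|}\Big)^{d-1}\mu_r(dq)\ll\rho+\rho_0^{1-d}\eps .
\end{equation}
If $q$ and $q'$ lie within $2r$ of a line, its direction belongs to a set of measure $O(\min\{1,(r/|q-q'|)^{d-1}\})$. Hence, for any interval $I$,
\begin{multline}\label{pair}
\mm\big\{(x,v): u(x,v,q)\in I,\ |b(x,v,q)|<2,\ |b(x,v,q')|<2\big\}\\
\ll|I|\,r^{d-1}\min\Big\{1,\Big(\frac r{|q-q'|}\Big)^{d-1}\Big\}.
\end{multline}
Let $\widehat N_I[\mu](x,v):=\mu_r\{q: u(x,v,q)\in I,\ |b(x,v,q)|<2\}$.

\begin{lem}\label{lem:counts}
Let $\mu$ be tame and $I\subset[-1,2]$ an interval. With integrals over $B'\times\US$,
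\begin{gather}
\int\widehat N_I[\mu]\,d\mm\ll|I|,\qquad \int\widehat N_I[\mu]^2\,d\mm\ll1,\label{counts1}\\
\int\widehat N_I[\scrQ]\big(\widehat N_I[\scrQ]-1\big)\,d\mm\ll|I|^2+o(1).\label{counts2}
\end{gather}
\end{lem}

\begin{proof}
The first bound is Fubini's theorem. For the second, integrate \eqref{pair} over $q$ and $q'$. Use tameness where $|q-q'|<\eps$, and \eqref{shell} elsewhere. For \eqref{counts2}, note that two distinct points of $\eps\scrQ$ in the same tube are at a distance between $\delta\eps$ and $|I|+4r$, and apply \eqref{pair} and \eqref{shell}.
\end{proof}

An \emph{encounter} with the scatterer $q$ is either a collision with it, or a passage through the point of closest approach with $1\leq|b|<2$. Since the flow preserves $\mm$, the flux of encounters with $q$ is at most $r^{d-1}dv\,db$. Thus, for any set $E$ of triples $(q,v,b)$ and any time interval $I$,
\begin{equation}\label{flux}
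\int_{B\times\US}\#\{\text{encounters in $E$ during $I$}\}\,d\mm\leq|I|\,r^{d-1}\sum_{q\in\eps\scrQ\cap B'}\iint\one_E(q,v,b)\,dv\,db .
\end{equation}
In particular the number $n(t)$ of collisions up to time $t$ has a bounded integral.

A \emph{cell decomposition} of $\US$ is a finite family of disjoint, connected, open sets whose union has full measure. Fix such a decomposition, a time $t$ and a small $\alpha>0$. We call a trajectory \emph{regular} if, up to time $t+1$:
\begin{itemize}
\item[(R1)] $x_0$ is at distance at least $10r$ from $\eps\scrQ$;
\item[(R2)] every collision has $|b|\in\scrR_\alpha$, and no encounter has $1\leq|b|\leq1+\alpha$;
\item[(R3)] the times $0,\tau_1,\tau_2,\ldots$ are at least $\alpha$ apart, and no $\tau_j$ is within $\alpha$ of $t$;
\item[(R4)] each of $v_0,v_1,\ldots$ is at distance at least $\sqrt r$ from the cell boundaries.
\end{itemize}
From now on $\omega(\alpha)$ denotes any quantity, independent of $r$, which tends to zero with $\alpha$.

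\begin{lem}\label{lem:regular}
The initial data in $B\times\US$ whose trajectory is not regular have measure at most $\omega(\alpha)+o(1)$. The function $\omega$ does not depend on the cell decomposition.
\end{lem}

\begin{proof}
(R1) fails on a set of measure $O(r)$. By \eqref{flux}, (R2) fails on a set of measure $\omega(\alpha)$, and a collision in $[0,\alpha]$ or $[t-\alpha,t+\alpha]$ has measure $O(\alpha)$. If a collision is followed by a flight shorter than $\alpha$, then by \eqref{shell} the outgoing velocity lies in a set of measure $O(\alpha)+o(1)$, which depends only on the scatterer. As the scattering map preserves $dv\,db$, \eqref{flux} bounds this event by $O(\alpha)+o(1)$. The same argument gives $o(1)$ for (R4), since the cell boundaries form a closed null set.
\end{proof}

\section{Averages along tubes}\label{sec:lines}

\begin{proof}[Proof of Lemma \ref{mainlem2}]
Put $\nu=\mu-c\,dx$, and choose $\chi\in C_c(\RR^d)$ with $\chi\geq\one_{B'}$. Expanding the square gives
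\begin{equation}\label{square}
\int\chi(x)\,|N[\nu]|^2\,d\mm=\iint K_r(q,q')\,\nu_r(dq)\,\nu_r(dq').
\end{equation}
Substitute $x=q-uv+rb$, and let $z$ be the projection of $r^{-1}(q-q')$ onto $v^\perp$. The kernel becomes
\begin{multline}
K_r(q,q')=r^{d-1}\int_{\US}\int_{v^\perp}\int_0^\eta\chi(q-uv+rb)\,\varphi(v,b)\,\varphi(v,b+z)\\
\times\one_{(0,\eta]}\big(u+(q'-q)\cdot v\big)\,du\,db\,dv .
\end{multline}
It is supported in a fixed compact set and is bounded by the right hand side of \eqref{pair}. Fix $\rho_0,\rho>0$ and split \eqref{square} into three ranges, using a continuous partition of unity between the last two.

\emph{The range $|q-q'|<\rho_0\eps$.} Here $K_r\ll r^{d-1}=\eps^d$. The contribution of $\mu_r\otimes\mu_r$ is therefore at most
\begin{equation}\label{diag}
C\limsup_{L\to\infty}L^{-d}\int_{B_L}\mu\big(B_{\rho_0}(x)\big)\,\mu(dx)+o(1),
\end{equation}
with $C$ independent of $\mu$. The terms involving Lebesgue measure are $O(\rho_0\eps)$ by \eqref{pair}, since $|q|^{1-d}$ has integral $O(\rho_0\eps)$ over $B_{\rho_0\eps}$.

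\emph{The range $\rho_0\eps\leq|q-q'|\leq2\rho$.} By \eqref{pair} and \eqref{shell} this contributes $O(\rho)+o(1)$.

\emph{The range $|q-q'|\geq\rho$.} The integrand vanishes unless $|z|<2$. This confines $v$ to two caps of radius $O(r/\rho)$ about $\pm\xi$, where $\xi=(q'-q)/|q'-q|$. On each cap we use $z$ as a new variable, identifying $v^\perp$ with $\xi^\perp$ by orthogonal projection. The Jacobian is a constant multiple of $(|q-q'|/r)^{d-1}(1+o(1))$. Hence $r^{-2(d-1)}K_r(q,q')$ converges, uniformly in this range, to a constant multiple of
\begin{equation}
|q-q'|^{1-d}\sum_{v=\pm\xi}\Big(\int\varphi(v,b)\,db\Big)^2\int_0^\eta\chi(q-uv)\,\one_{(0,\eta]}\big(u+(q'-q)\cdot v\big)\,du .
\end{equation}
This function of $(q,q')$ is continuous. The measures $r^{d-1}\nu_r$ have locally bounded variation and converge vaguely to zero. The contribution of this range is thus $o(1)$.

The lemma follows on letting $\rho\to0$ and taking the infimum over $\rho_0$ in \eqref{diag}.
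\end{proof}

\section{Martingale estimates}\label{sec:mart}

Fix $e$ and $R$, and write $\mu=\mu^{e,R}$, $\nu=\scrQ^\circ-\mu$. Since $\delta<1$ and $\scrA$ is $\scrT$-measurable, the restrictions of $\scrQ$ and $\scrQ^\circ$ to $\{x\cdot e<j\}$ are $\scrG_{j+1}$-measurable. We call a random function $F$ on $\RR^d$ \emph{predictable} if its restriction to $\eps S_j$ is $\scrG_{j-R}$-measurable for every $j$.

\begin{lem}\label{lem:azuma}
Let $F_{r,p}$ be predictable functions, where $p$ ranges over a compact subset of a Euclidean space. Suppose that, with a deterministic constant $C$, they vanish outside $B_C$ and satisfy $|F_{r,p}|\leq Cr^{d-1}$. Suppose also that $\int F_{r,p}\,d\nu_r$ is locally Lipschitz in $(r,p)$ with constant at most $r^{-C}$, for small $r$. Then almost surely
\begin{equation}
\lim_{r\to0}\;\sup_p\Big|\int F_{r,p}\,d\nu_r\Big|=0 .
\end{equation}
\end{lem}

\begin{proof}
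For fixed $(r,p)$ put $Y_j=\int_{\eps S_j}F_{r,p}\,d\nu_r$. Only $O(\eps^{-1})$ of these are non-zero, and tameness gives $|Y_j|\ll r^{d-1}\eps^{1-d}=\eps$. The variable $Y_j$ is $\scrG_{j+2}$-measurable, and $\Exp(Y_j\mid\scrG_{j-R})=0$ by the definition of $\mu$. Along each residue class modulo $R+2$ the $Y_j$ are therefore martingale differences. By Azuma's inequality there is $c>0$ such that
\begin{equation}
\Prob\Big(\Big|\sum_jY_j\Big|>\eps^{1/4}\Big)\leq2(R+2)\exp(-c\,\eps^{-1/2}).
\end{equation}
For $2^{-k-1}\leq r\leq2^{-k}$, apply this on a net of values of $(r,p)$ with mesh $2^{-(C+1)k}$. The net has $2^{O(k)}$ elements, so the probabilities are summable. The Borel-Cantelli lemma and the Lipschitz bound complete the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mainlem1}]
By the ergodic theorem for $\ZZ^d$, the set $\scrQ^\circ$ has a density almost surely. This density is almost surely unchanged by any fixed translation, so it equals $\kappa_\delta$ by ergodicity. Apply Lemma \ref{lem:azuma} to $F=r^{d-1}f$, for $f$ in a countable dense family of compactly supported Lipschitz functions. It follows that $\mu$ has the same density.

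Divide each unit cube $m+[0,1)^d$, $m\in\ZZ^d$, into cubes $D$ of side $1/k$, and let $Z_m=\sum_D\mu(D)^2$. The family $(Z_m)$ is stationary and bounded. A ball of radius $1/k$ centered in $D$ meets only $D$ and its neighbours. The ergodic theorem thus gives
\begin{equation}\label{atoms}
\Exp\,a(\mu)\ll\Exp Z_0=\sum_{D\subset[0,1)^d}\Exp\Big[\Exp\big(\#(\scrQ^\circ\cap D)\bigm|\scrG_{j-R}\big)^2\Big],
\end{equation}
where $j\in\{-1,0\}$ is the index of the slab containing $(0,1)^d$.

We have $\scrT\subset\scrG_{-L}\subset\sigma(\scrP\setminus B_L)$, so $\scrG_{j-R}$ decreases to $\scrT$ as $R\to\infty$. By reverse martingale convergence, the right hand side of \eqref{atoms} tends to $\Exp\sum_D\lambda^\circ(D)^2$, where $\lambda^\circ$ is the conditional intensity of $\scrQ^\circ$ given $\scrT$. This measure is tame with a deterministic bound. It is dominated by the restriction of $\lambda$ to $\RR^d\setminus\scrA$, and so has no atoms. Hence $\Exp\sum_D\lambda^\circ(D)^2\to0$ as $k\to\infty$. We conclude that $\Exp\inf_Ra(\mu^{e,R})=0$.
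\end{proof}

We now apply Lemma \ref{lem:azuma} to rays that issue from a point $y$ and have already travelled freely for a distance $\ell$. Let $\varphi$ be as in Lemma \ref{mainlem3} and fix $\alpha<\eta/4$. Let $\chi_1,\chi_2,\chi_3$ be the continuous, piecewise linear cutoff functions determined by
\begin{equation}
\begin{aligned}
\chi_1&=1\text{ on }[0,1+\alpha/3], &\qquad \chi_1&=0\text{ on }[1+2\alpha/3,\infty),\\
\chi_2&=1\text{ on }[8r,\ell+\alpha/4], & \chi_2&=0\text{ outside }[4r,\ell+\alpha/2],\\
\chi_3&=1\text{ on }[\ell+2\alpha,\ell+\eta-\alpha], & \chi_3&=0\text{ outside }[\ell+\alpha,\ell+\eta].
\end{aligned}
\end{equation}
With $u=u(y,v,q)$ and $b=b(y,v,q)$, define
\begin{equation}\label{WH}
W_{y,\ell}(v):=\prod_{q\in\eps\scrQ}\big(1-\chi_1(|b|)\chi_2(u)\big),\qquad
H_{y,\ell}(v):=\int\chi_3(u)\,\varphi(v,b)\,\nu_r(dq).
\end{equation}
Here $W$ is a smoothed indicator of the event that the first part of the ray is unobstructed, and $H$ is a smoothed version of $N[\nu]$ for the next part.

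\begin{lem}\label{lem:source}
Let $U\subset\US$ be measurable and $T>0$. Almost surely
\begin{equation}
\lim_{r\to0}\;\sup_{|y|\leq T,\ 0\leq\ell\leq T}\Big|\int_UW_{y,\ell}(v)\,H_{y,\ell}(v)\,dv\Big|=0 .
\end{equation}
\end{lem}

\begin{proof}
The integral equals $\int F\,d\nu_r$, where
\begin{equation}
F(q)=\int_UW_{y,\ell}(v)\,\chi_3\big(u(y,v,q)\big)\,\varphi\big(v,b(y,v,q)\big)\,dv .
\end{equation}
This function has bounded support, on which $|q-y|\geq\alpha$. The directions that contribute to $F(q)$ form a set of measure $O((r/\alpha)^{d-1})$, so $|F|\leq Cr^{d-1}$.

Suppose $v$ contributes to $F(q)$, and $q'$ contributes a non-trivial factor to $W_{y,\ell}(v)$. Then $(q-q')\cdot v\geq\alpha/2$, and the component of $q-q'$ orthogonal to $v$ has length at most $3r$. Since $v\cdot e\geq1/(2\sqrt d)$, we get
\begin{equation}
(q-q')\cdot e\geq\frac{\alpha}{4\sqrt d}-3r>(R+3)\,\eps
\end{equation}
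for small $r$. Hence $F$ is predictable.

Finally, \eqref{WH} involves a total mass $O(r^{1-d})$, and all cutoffs have Lipschitz constants polynomial in $1/r$. The integral is thus Lipschitz in $(r,y,\ell)$ with a constant polynomial in $1/r$, and Lemma \ref{lem:azuma} applies.
\end{proof}

\section{Wave fronts}\label{sec:fronts}

The earlier flights of a trajectory need not lie in the half-space behind the particle, so Lemma \ref{lem:azuma} cannot be applied to $\Psi$ directly. We therefore group the trajectories into families on which the earlier flights are almost constant, while the present direction still ranges over a cell of fixed size.

\begin{lem}\label{lem:fronts}
For every small $\alpha>0$ there are a constant $K$ and a decomposition of $\US$ into cells of diameter at most $\alpha$, with the following property. For all sufficiently small $r$ and every $x_0$ satisfying (R1), there are families $\mathfrak F_0,\mathfrak F_1,\ldots$, each consisting of disjoint sets of initial directions, such that for $\Pi\in\mathfrak F_n$:
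\begin{itemize}
\item[(F1)] all trajectories in $\Pi$ have the same first $n$ scatterers, and each $v_j$, $j\leq n$, stays in a single cell;
\item[(F2)] $v_0\mapsto v_n$ is a $C^1$ diffeomorphism from $\Pi$ onto a cell $U$, and its Jacobian varies by a factor of at most $(1+\alpha^2)^n$;
\item[(F3)] the point $y(v_n)$ at which the particle leaves the $n$th scatterer varies by at most $\alpha r/10$, and $\|Dy\|\leq Kr$ (we set $y=x_0$ if $n=0$).
\end{itemize}
Every regular trajectory from $x_0$ with $n(t)\geq n$ belongs to some $\Pi\in\mathfrak F_n$.
\end{lem}

\begin{proof}
By the inverse function theorem and compactness, there are constants $\rho_0\in(0,\alpha/10)$, $\rho_1>0$ and $K$, depending only on $\alpha$, for which the following holds. Let $(v^*,b^*)\in\scrS$ with $|b^*|\in\scrR_\alpha$, and let $D$ be the ball $|z|\leq\rho_0$ in $(v^*)^\perp$. Let $z\mapsto(v(z),b(z))$ be a map from $D$ to $\scrS$ that is sufficiently $C^1$-close to $z\mapsto(v^*,b^*+z)$. Then:
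\begin{itemize}
\item[(a)] $z\mapsto v_+(v(z),b(z))$ is a diffeomorphism onto a set containing the cap of radius $\rho_1$ about its value at $z=0$;
\item[(b)] its Jacobian varies by a factor of less than $1+\alpha^2/2$;
\item[(c)] the exit point varies by at most $\alpha r/10$, and its derivative with respect to $v_+$ has norm at most $Kr$.
\end{itemize}
We choose cells of diameter less than $\min(\alpha,\rho_1)$, let $\mathfrak F_0$ be the family of cells, and proceed by induction.

Let $\Pi\in\mathfrak F_n$ contain a regular trajectory with $n(t)\geq n+1$. Denote by $v^*$ its velocity after the $n$th collision, by $q$ the next scatterer and by $b^*$ the impact parameter there. Put $\ell^*=u(y(v^*),v^*,q)$; by (R3), $\ell^*\geq\alpha$. For $z\in D$ set
\begin{equation}
v(z)=\frac{v^*+rz/\ell^*}{|v^*+rz/\ell^*|},\qquad b(z)=b\big(y(v(z)),v(z),q\big).
\end{equation}
By (R4) these directions lie in $U$ when $r$ is small. By (F3) the derivative of $r^{-1}y(v(z))$ is $O(Kr/\alpha)$. Since $y(v^*)-q=rb^*-\ell^*v^*$, we obtain
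\begin{equation}
v(z)=v^*+o(1),\qquad b(z)=b^*+z+o(1)\qquad\text{in }C^1(D),
\end{equation}
uniformly in all the data. So (a)--(c) apply.

Until they reach $q$, the rays $(y(v(z)),v(z))$ stay within $\alpha r/5$ of the regular flight. By (R1), (R2) and the separation of $\eps\scrQ$, that flight keeps a distance of at least $(1+\alpha)r$ from every center other than those of the scatterers at its ends. Each of these rays therefore has its next collision with $q$.

Let $U'$ be the cell containing the velocity $v_{n+1}$ of the regular trajectory. Let $\Pi'\subset\Pi$ correspond to those $z\in D$ for which $v_+(v(z),b(z))\in U'$. The Jacobian of $z\mapsto v(z)$ is constant up to a factor $1+o(1)$. Hence (a)--(c) imply (F1)--(F3) for $\Pi'$, with $n+1$ in place of $n$.

We let $\mathfrak F_{n+1}$ consist of all sets $\Pi'$ so obtained. If two of them intersect, they have the same $\Pi$, $q$ and $U'$. They are then images of continuous right inverses, on the connected set $U'$, of the local diffeomorphism $v_0\mapsto v_{n+1}$. Two such inverses that agree at one point agree everywhere, so the sets coincide.
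\end{proof}

\section{Proof of Lemma \ref{mainlem3}}\label{sec:proof}

Let $\mu=\mu^{e,R}$ and $\nu=\scrQ^\circ-\mu$. We fix a realization for which Lemma \ref{lem:source} holds for all rational $\alpha$, all cells $U$ provided by Lemma \ref{lem:fronts}, and all $T\in\NN$. Suppose $\Psi$ vanishes unless $x_0\in B$. We write $N$ and $\widehat N_I$ for the values of $N[\nu]$ and $\widehat N_I[\scrQ+\mu]$ at $(x(t),v(t))$. By the invariance of $\mm$, the bounds \eqref{counts1} hold for these functions of the initial data.

Fix $\alpha$, let $r$ be small, and fix $x_0\in B$ satisfying (R1). Call $\Pi\in\mathfrak F_n$ \emph{active} if it contains a regular trajectory with $n(t)\geq n$. In that case $n\leq t/\alpha$, and we choose one such trajectory as a reference. Let $y$ be its $n$th exit point and put $\ell=t-\tau_n$, where $\tau_0=0$. Let $\Psi_\Pi$ be the value of $\Psi$ on the record formed by its first $n$ collisions. On $\Pi$ define
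\begin{equation}
W_\Pi:=W_{y,\ell}(v_n),\qquad H_\Pi:=H_{y,\ell}(v_n).
\end{equation}

By (F1), the times $\tau_1,\ldots,\tau_n$ vary on $\Pi$ by $O(nr)=o(1)$. In view of (R3), all trajectories in $\Pi$ therefore have $n(t)\geq n$. By (F3), the actual flight after the $n$th collision is parallel to the ray $(y,v_n)$ and within $\alpha r/10$ of it. The choice of $\chi_1$ and $\chi_2$ now has two consequences.
\begin{itemize}
\item If $W_\Pi>0$, then $n(t)=n$. Indeed, a scatterer hit by this flight before time $t$ would have $\chi_1\chi_2=1$.
\item If the trajectory is regular and $n(t)=n$, then $W_\Pi=1$. Indeed, a scatterer with $\chi_1\chi_2>0$ would cause a further collision, or an encounter with $|b|\leq1+\alpha$, before time $t+\alpha$. This is excluded by (R2) and (R3).
\end{itemize}
Thus $\sum_\Pi\one_\Pi W_\Pi$, summed over all active $\Pi$, takes values in $[0,1]$ and equals $1$ on regular trajectories. It follows that
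\begin{equation}\label{step1}
\int\Psi N\,dv_0=\sum_\Pi\int_\Pi W_\Pi\Psi N\,dv_0+O\Big(\int\one_{\mathrm{irregular}}\,\widehat N_{[-1,2]}\,dv_0\Big).
\end{equation}

Consider a trajectory in $\Pi$ with $W_\Pi>0$. By (F1) and the uniform continuity of $\Psi$, we have $|\Psi-\Psi_\Pi|\leq\omega(\alpha)$. For every point $q$,
\begin{equation}
u(x(t),v_n,q)=u(y,v_n,q)-\ell+o(1),\qquad |b(x(t),v_n,q)-b(y,v_n,q)|\leq\frac{\alpha}{10}.
\end{equation}
Since $\varphi$ is Lipschitz, this yields $|H_\Pi|\ll\widehat N_{[-1,2]}$ and
\begin{equation}
|N-H_\Pi|\ll\alpha\widehat N_{[-1,2]}+\widehat N_{[-\alpha,3\alpha]}+\widehat N_{[\eta-2\alpha,\eta+\alpha]} .
\end{equation}
We may thus replace $\Psi N$ by $\Psi_\Pi H_\Pi$ in \eqref{step1}. By (F2) the Jacobian of $v_0\mapsto v_n$ is constant on $\Pi$ up to a factor $(1+\alpha^2)^{t/\alpha}=1+O(\alpha)$. Hence
\begin{equation}
\int_\Pi W_\Pi H_\Pi\,dv_0=\frac{|\Pi|}{|U|}\int_UW_{y,\ell}\,H_{y,\ell}\,dv+O\Big(\alpha\int_\Pi W_\Pi\,\widehat N_{[-1,2]}\,dv_0\Big).
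\end{equation}
By Lemma \ref{lem:source} the first term is at most $g_r|\Pi|$ in absolute value, where $g_r\to0$ and $g_r$ does not depend on $x_0$ or $\Pi$. Moreover $\sum_\Pi|\Pi|\leq\int(1+n(t))\,dv_0$, because the members of each $\mathfrak F_n$ are disjoint. Altogether,
\begin{multline}
\Big|\int\Psi N\,dv_0\Big|\ll\int\Big[\big(\one_{\mathrm{irregular}}+\omega(\alpha)\big)\widehat N_{[-1,2]}\\
+\widehat N_{[-\alpha,3\alpha]}+\widehat N_{[\eta-2\alpha,\eta+\alpha]}+g_r\big(1+n(t)\big)\Big]\,dv_0 .
\end{multline}
This bound is trivial when $x_0$ violates (R1). We integrate it over $x_0\in B$, and use \eqref{counts1}, \eqref{flux}, Lemma \ref{lem:regular} and the Cauchy-Schwarz inequality. The result is
\begin{equation}
\limsup_{r\to0}\Big|\int\Psi N\,d\mm\Big|\leq\omega(\alpha).
\end{equation}
Letting $\alpha\to0$ proves Lemma \ref{mainlem3}. \qed

\section{From collision rates to the flight process}\label{sec:limit}

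Fix $T>0$ and a realization for which Proposition \ref{prop:key} holds. Let $\QQ_r$ be the image of $\mm$, restricted to the exterior of the scatterers, under the map that assigns to a trajectory its record in $\Omega_T$. By \eqref{flux}, the restrictions of $\QQ_r$ to $\{x_0\in B\}$ are tight for every ball $B$. So every sequence $r\to0$ has a subsequence along which all these restrictions converge weakly. Let $\QQ$ be such a limit.

The $(x_0,v_0)$-marginal of $\QQ$ is $\mm$. By \eqref{flux} and Lemma \ref{lem:regular}, $n(T)$ is integrable on $\{x_0\in B\}$, and $\QQ$-almost surely the collision times are distinct and avoid any given time. Since the flow is reversible and preserves $\mm$, the measure $\QQ$ is invariant under the time reversal
\begin{equation}\label{reversal}
\big(x_0,(v(s))_{s\leq T}\big)\mapsto\big(x_0+X(T),(-v(T-s))_{s\leq T}\big),
\end{equation}
under which each collision keeps its mark $\iota_j$.

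For $\psi\in C(\US\times\US)$ put $\overline\psi(v):=\int_{|b|<1}\psi(v,v_+(v,b))\,db$.

\begin{prop}\label{prop:mart}
For every ball $B$ and every such $\psi$, the process
\begin{equation}\label{martingale}
\sum_{\tau_j\leq t}\iota_j\,\psi(v_{j-1},v_j)-\kappa_\delta\int_0^t\overline\psi(v(s))\,ds
\end{equation}
is a martingale under $\QQ(\,\cdot\mid x_0\in B)$, with respect to the filtration generated by the record.
\end{prop}

\begin{proof}
Let $D_{t,\eta}=\iota_j\psi(v_{j-1},v_j)$ if the first collision after time $t$ is the $j$th and occurs by time $t+\eta$. Otherwise let $D_{t,\eta}=0$. Take $\varphi(v,b)=\psi(v,v_+(v,b))\one_{\{|b|<1\}}$ in \eqref{Ndef}.

If the tube ahead of the particle contains at most one center, and there is none just beyond its end, then $D_{t,\eta}=N[\scrQ^\circ]$. Hence, with all counts evaluated at $(x(t),v(t))$,
\begin{equation}
\big|D_{t,\eta}-N[\scrQ^\circ]\big|\ll\widehat N_{(0,\eta]}[\scrQ]\big(\widehat N_{(0,\eta]}[\scrQ]-1\big)+\widehat N_{[\eta,\eta+r]}[\scrQ].
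\end{equation}
Lemma \ref{lem:counts} and Proposition \ref{prop:key} now give
\begin{equation}\label{onestep}
\Big|\int\Psi\cdot\big(D_{t,\eta}-\kappa_\delta\,\eta\,\overline\psi(v(t))\big)\,d\QQ\Big|\leq C\eta^2\|\Psi\|_\infty
\end{equation}
for all $\Psi\in C_c(\Omega_t)$ supported in $\{x_0\in B\}$. We have used that the integrand is continuous $\QQ$-almost everywhere. The constant $C$ does not depend on $\Psi$, $t$ or $\eta$, so \eqref{onestep} extends to all bounded measurable $\Psi$ that vanish unless $x_0\in B$.

Let $s<t$ with $t-s$ rational, and let $\Psi$ depend only on the record up to time $s$. Sum \eqref{onestep} over a partition of $[s,t]$ into intervals of length $\eta$, and let $\eta\to0$. The sum of the $D$'s converges to the sum over the collisions in $(s,t]$, and is dominated by $\|\psi\|_\infty n(T)$. This proves the martingale identity for such $s$ and $t$. The general case follows by right continuity.
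\end{proof}

Proposition \ref{prop:mart} identifies the compensator of the collisions with free scatterers. A point process is determined by its compensator \cite{Ja}, so we obtain two conclusions.
\begin{itemize}
\item[(C1)] Given $(x_0,v_0)$, the times of these collisions form a Poisson process of rate $\kappa_\delta\sigmabar$. (Take $\psi=1$.)
\item[(C2)] If $\kappa=1$, then all $\iota_j=1$, and $\QQ$ is the law of the Boltzmann flight process with its collision rate multiplied by $\kappa_\delta$.
\end{itemize}

The next proposition bounds the displacement without any information about the pinned scatterers.

\begin{prop}\label{prop:msd}
If $\kappa_\delta>0$, then for every $L>0$
\begin{equation}
\frac1{|B_L|}\int_{x_0\in B_L}|X(T)|^2\,d\QQ\leq\frac{2T}{\kappa_\delta\gamma}\Big(1+\frac TL\Big)^d .
\end{equation}
\end{prop}

\begin{proof}
Let $J=\sum_{\tau_j\leq T}\iota_j(v_j-v_{j-1})$. By \eqref{moments} and Proposition \ref{prop:mart},
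\begin{equation}
M:=J+\kappa_\delta\gamma\,X(T)
\end{equation}
is the final value of a martingale whose predictable quadratic variation has trace $2\kappa_\delta\gamma T$. Therefore
\begin{equation}\label{forward}
\int_{x_0\in B}|M|^2\,d\QQ=2\kappa_\delta\gamma T\,|B|
\end{equation}
for every ball $B$.

The reversal \eqref{reversal} leaves $J$ unchanged and changes the sign of $X(T)$. It thus transforms $M$ into $M':=J-\kappa_\delta\gamma X(T)$. If $x_0\in B_L$, then $x_0+X(T)\in B_{L+T}$. The invariance of $\QQ$ and \eqref{forward} give
\begin{equation}
\int_{x_0\in B_L}|M'|^2\,d\QQ\leq2\kappa_\delta\gamma T\,|B_{L+T}| .
\end{equation}
Since $2\kappa_\delta\gamma X(T)=M-M'$, the claim follows from the triangle inequality.
\end{proof}

\section{General media}\label{sec:general}

It remains to restore the points of $\scrP\setminus\scrQ$. Let $\vartheta_\delta$ be their intensity. As $\scrP$ is locally finite and has finite intensity, $\vartheta_\delta\to0$ and $\kappa_\delta\to\kappa$ when $\delta\to0$.

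\begin{lem}\label{lem:trunc}
Almost surely, the initial data in $B\times\US$ for which the trajectories among $\eps\scrP$ and $\eps\scrQ$ differ before time $T$ have measure at most
\begin{equation}
\sigmabar T\,|B'|\,\vartheta_\delta+o(1).
\end{equation}
\end{lem}

\begin{proof}
The scatterers that were removed are disjoint from those that were kept. The two trajectories therefore agree until the one among $\eps\scrQ$ meets a removed scatterer. For a given removed scatterer this happens on a set of measure at most $\sigmabar Tr^{d-1}+O(r^d)$, by the invariance of $\mm$. By the ergodic theorem, the number of removed centers in $B'$ is $(\vartheta_\delta|B'|+o(1))\,r^{1-d}$.
\end{proof}

In particular, the probability that the particle is stopped in bounded time tends to zero.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Fix a realization for which Proposition \ref{prop:key} and Lemma \ref{lem:trunc} hold for all rational $\delta$. Assume first that $\Lambda$ has a continuous, compactly supported density. By (C2) the limit point $\QQ$ is unique. Hence the record of the motion among $\eps\scrQ$ converges to that of the Boltzmann flight process with rate $\kappa_\delta\sigmabar$. Lemma \ref{lem:trunc} allows us to let $\delta\to0$, which gives convergence of the record on every bounded time interval for the motion among $\eps\scrP$. A general absolutely continuous $\Lambda$ is handled by approximating its density in $L^1$. Both assertions of the theorem follow.
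\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
By Theorem \ref{thm:main1}, we need only consider the Boltzmann flight process. By \eqref{moments}, the process $v(t)-v_0+\gamma X(t)$ is a martingale with bounded jumps. By isotropy, its predictable covariation grows at the rate
\begin{equation}
\frac{2\gamma}{d}\,I_d+c\,\Big(v\otimes v-\frac1dI_d\Big)
\end{equation}
for some constant $c$. The matrix $v\otimes v-I_d/d$ is an eigenfunction of the collision operator in \eqref{LB}, with the negative eigenvalue $-\frac d{d-1}\int_{|b|<1}\sin^2\theta(|b|)\,db$. Its time average therefore tends to zero in probability. The martingale invariance principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Statement (i) follows from (C1) and Lemma \ref{lem:trunc}, exactly as in the proof of Theorem \ref{thm:main1}.

For (ii), the stationarity of $\scrP$ allows us to take $x_0$ uniformly distributed in $B_L$. We always have $|X(t)|\leq t$. Apply Proposition \ref{prop:msd} and Lemma \ref{lem:trunc}, and let $\delta\to0$. For almost every realization, the mean of $|X(t)|^2$ over $(x_0,v_0)$ then has upper limit at most
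\begin{equation}
\frac{2t}{\kappa\gamma}\Big(1+\frac tL\Big)^d
\end{equation}
as $r\to0$. By the reverse Fatou lemma, the same bound holds after averaging over $\scrP$. Letting $L\to\infty$ gives \eqref{msd}.
\end{proof}

\end{document}
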